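\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\title{Higher order concentration inequalities\\ via spectral independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare polynomials in dependent random variables $X_1,\ldots,X_n$ with polynomials in independent ones. The assumption on the dependence is spectral independence, a variance bound for additive functionals which persists when some of the variables are fixed. For bounded variables this assumption alone implies that the moments of every centered multilinear polynomial, with coefficients in any normed space, are dominated by those of an explicit Gaussian chaos. For real coefficients a Rademacher chaos suffices. If the marginals are stable under conditioning, then $U$-statistics of every order are dominated by a Poisson chaos built from the marginals, with constants that do not depend on the state spaces. In this class, spectral independence is also necessary for the comparison to hold under all conditionings.

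No logarithmic Sobolev inequality is needed. Applications include Hanson--Wright inequalities in normed spaces, multilevel inequalities for random bases of an arbitrary matroid and random matchings of an arbitrary graph, and Bernstein inequalities for $U$-statistics of random colorings and of the hard-core model.
\end{abstract}

\section{Introduction}

The concentration of measure phenomenon is best understood for Lipschitz functions of independent random variables, see \cite{Led01,BLM13}. Much work has gone into relaxing either of these two requirements. Here we relax both.

The basic example of a function which is not Lipschitz is a quadratic form. If $X_1,\ldots,X_n$ are independent, centered and bounded by one, and $A$ is a symmetric matrix with zero diagonal, the Hanson--Wright inequality states that
\begin{equation}\label{eq:HW}
\PP\big(|X^TAX-\E X^TAX|\ge t\big)\le 2\exp\Big(-\frac1C\min\Big(\frac{t^2}{|A|_{\mathrm{HS}}^2},\frac{t}{|A|_{\mathrm{op}}}\Big)\Big).
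\end{equation}
Bounds with several regimes of decay, such as this one, are called \emph{multilevel} or \emph{higher order} concentration inequalities. For independent variables their theory is highly developed. We mention the results of Lata{\l}a \cite{La06} on Gaussian chaos, of Adamczak and Wolff \cite{AW15} on polynomials, and of Gin\'e, Lata{\l}a and Zinn \cite{GLZ00} and Adamczak \cite{Ad06} on $U$-statistics. There has been recent progress on Rademacher chaos \cite{Me26} and on Gaussian chaos in Banach spaces \cite{ALM20,BMM26,Zh26}.

For dependent variables, the standard route leads through functional inequalities. G\"otze, Sambale and Sinulis \cite{GSS} obtained multilevel bounds for bounded functionals, suprema of chaos and $U$-statistics from the logarithmic Sobolev inequality
\begin{equation}\label{eq:LSI}
\Ent(f^2)\le 2\sigma^2\sum_{i=1}^n\E\Var\big(f(X)\mid (X_j)_{j\ne i}\big).
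\end{equation}
Polynomials in the Ising model were treated in \cite{AKPS19}. Adamczak, Polaczyk and Strzelecki \cite{APS22} weakened \eqref{eq:LSI} to a modified logarithmic Sobolev inequality, and certain negatively dependent variables were studied in \cite{AP23}. This route has some limitations. Inequality \eqref{eq:LSI} is a statement about all functions, and it fails for many natural models with hard constraints. The bounds for suprema in \cite{GSS} are expressed through expected suprema under the dependent law, which remain to be estimated. The bounds for $U$-statistics use only the supremum of the kernel, and not its variance.

A weaker notion of weak dependence has meanwhile become central to the theory of Markov chains. \emph{Spectral independence}, introduced by Anari, Liu and Oveis Gharan \cite{ALO20}, involves only correlations between pairs of variables. For spin systems of bounded degree with marginals bounded below it implies \eqref{eq:LSI}, by a theorem of Chen, Liu and Vigoda \cite{CLV21}; see \cite{CE22,CF24} for results on unbounded degrees. For general measures it does not. It is known to give sub-Gaussian tails for linear functions of binary variables \cite{CE22}, and a stronger variant gives matrix Chernoff bounds \cite{KKS22}.

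The aim of this article is to show that spectral independence is all that is needed for the higher order concentration of polynomials. We prove comparison theorems which bound the moments of a polynomial in $X$ by those of a chaos in independent variables, so that the results listed above can be transferred. To our knowledge, even \eqref{eq:HW} was not known under spectral independence alone.

\medskip
\noindent\textbf{Notations.} The random vector $X=(X_1,\ldots,X_n)$ takes values in a product of finite sets $\X_1,\ldots,\X_n$. It has law $\mu$ and marginals $\mu_i$, and we discard symbols $a\in\X_i$ with $\mu_i(a)=0$. We write $[n]=\{1,\ldots,n\}$ and $X_S=(X_i)_{i\in S}$. A \emph{pinning} $\tau$ is an event $\{X_S=x_S\}$ of positive probability, where $S$ may be empty, and $\mu^\tau$ is the corresponding conditional law. The Euclidean, $\ell^1$ and $\ell^\infty$ norms are $|\cdot|$, $|\cdot|_1$ and $|\cdot|_\infty$. For a random element $U$ of a normed space we put $\|U\|_p=(\E\|U\|^p)^{1/p}$, and $\E_X$ denotes integration over $X$ only. The derivative of $f$ in direction $v$ is $\partial_vf$, and $\nabla^{(k)}f$ is the tensor of partial derivatives of order $k$. Finally, $H(\nu|\mu)$ is the relative entropy and $\osc g=\max g-\min g$. Constants $C$ may change from line to line.

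\subsection{Main results}

Let $\eta\ge1$. We call $X$, or $\mu$, \emph{$\eta$-spectrally independent} if for every pinning $\tau$ and all functions $g_i:\X_i\to\R$
\begin{equation}\label{eq:SI}
\Var_{\mu^\tau}\Big(\sum_{i=1}^n g_i(X_i)\Big)\le\eta\sum_{i=1}^n\Var_{\mu^\tau}\big(g_i(X_i)\big).
\end{equation}
For binary variables this means that all conditional correlation matrices have norm at most $\eta$. Independent variables have $\eta=1$. If \eqref{eq:LSI} holds under all pinnings, then $\eta\le\sigma^2$, see Section~\ref{sec:discussion}.

For the first two theorems we assume that
\begin{equation}\label{eq:ball}
\X_i\subset\{x\in\R^q:|x|_1\le1\}\qquad\text{for all } i\in[n],
\end{equation}
where $q$ is arbitrary. A map $f$ on $(\R^q)^n$ is \emph{multi-affine} if it is affine in each of its $n$ arguments. For $q=1$ we are thus considering multilinear polynomials of variables in $[-1,1]$. Taking for $\X_i$ the standard basis of $\R^q$, every function on $[q]^n$ has a multi-affine extension. Let $G^1,G^2,\ldots$ be standard Gaussian vectors in $\R^{qn}$, and let $\eps^1,\eps^2,\ldots$ be uniform on $\{-1,1\}^{qn}$, all independent.

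\begin{theorem}\label{thm:main}
Let $X$ be $\eta$-spectrally independent and satisfy \eqref{eq:ball}. Let $f$ be a multi-affine polynomial of degree at most $d$ with values in a normed space $\mathcal B$. There is an absolute constant $c$ such that for all $p\ge1$
\begin{equation}\label{eq:gauss}
\|f(X)-\E f(X)\|_p\le\sum_{k=1}^d(c\eta)^k\,\big\|\big\langle\E\nabla^{(k)}f(X),\,G^1\otimes\cdots\otimes G^k\big\rangle\big\|_p .
\end{equation}
If $\mathcal B=\R$ and $p\ge2$, then
\begin{equation}\label{eq:rad}
\|f(X)-\E f(X)\|_p\le\sum_{k=1}^d(c\eta)^k\,\big\|\big\langle\E\nabla^{(k)}f(X),\,\eps^1\otimes\cdots\otimes\eps^k\big\rangle\big\|_p .
\end{equation}
Both inequalities hold for multi-affine $f$ of any degree if, in the term $k=d$, we replace $\E\nabla^{(d)}f(X)$ by $\nabla^{(d)}f(z)$ and take the supremum of this term over $|z|_\infty\le85\eta$.
\end{theorem}

The theorem requires no Gibbs structure and no lower bound on the marginals. If $X$ is uniform on $\{-1,1\}^n$, the two sides of \eqref{eq:rad} are equivalent up to constants depending on $d$, by decoupling \cite{Kw87}. In this sense independent signs are the worst case, for every polynomial and every $p$.

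To illustrate the result, let $q=1$ and $f(x)=(x-\E X)^TA(x-\E X)$ with $A$ as in \eqref{eq:HW}. The term $k=1$ vanishes, and we obtain \eqref{eq:HW} for $X-\E X$, with $A$ replaced by $\eta^2A$ on the right hand side. For $d=1$ and binary variables, a bound of the type \eqref{eq:gauss} also follows from \cite{CE22} and Talagrand's majorizing measure theorem. The main content of Theorem~\ref{thm:main} is the case $d\ge2$.

The proof rests on a structural result. It says that a spectrally independent vector has the same multilinear moments as a bounded and uniformly log-concave one.

\begin{theorem}\label{thm:dilation}
Let $X$ be $\eta$-spectrally independent and satisfy \eqref{eq:ball}, and put $L=85\eta$. On an extension of the probability space there is a random vector $Z=(Z_1,\ldots,Z_n)$ in $(\R^q)^n$ with the following properties.
\begin{enumerate}
\item[(i)] Given $X$, the vectors $Z_1,\ldots,Z_n$ are independent and $\E[Z_i\mid X]=X_i$.
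\item[(ii)] $Z$ has a density $e^{-V}$ on a cube contained in $[-L,L]^{qn}$, where $V$ is smooth and $\nabla^2V\ge L^{-2}\,\mathrm{Id}$.
\end{enumerate}
\end{theorem}

That adding Gaussian noise can produce log-concavity is well known; see Bauerschmidt and Bodineau \cite{BB19} and \cite{AHL23}. Those arguments use a covariance bound under \emph{all} external fields. Such a bound is much stronger than \eqref{eq:SI}, and it fails for instance in the hard-core model. We use bounded noise instead, and show that \eqref{eq:SI} survives the small fields which this noise creates.

Theorem~\ref{thm:main} does not take advantage of small probabilities, which matter for large alphabets and sparse models. Our third result does. We call $\mu$ \emph{$B$-stable} if
\begin{equation}\label{eq:stable}
\mu^{\tau'}(X_i=a)\le B\,\mu^{\tau}(X_i=a)
\end{equation}
whenever the pinning $\tau'$ extends $\tau$ and does not fix the site $i$. This is a version of the marginal stability of \cite{CE22,CFYZ22}. Product measures are $1$-stable.

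Let now the $\X_i$ be arbitrary finite sets. A function $f:\prod_i\X_i\to\R$ has \emph{order at most $d$} if it is a sum of functions of at most $d$ coordinates each. In other words, $f(X)$ is a generalized $U$-statistic. We identify $a\in\X_i$ with the point mass $\delta_a$, and extend $f$ to signed measures $m_i$ of total mass one by $f(m_1,\ldots,m_n)=\int f\,d(m_1\otimes\cdots\otimes m_n)$. Consider the random direction
\begin{equation}\label{eq:xi}
\xi=(\xi_1,\ldots,\xi_n),\qquad \xi_i=\sum_{l=1}^{N_i}\eps_{il}\,(\delta_{Y_{il}}-\mu_i).
\end{equation}
Here $N_i$ is Poisson with mean one, $Y_{il}$ has law $\mu_i$, and $\eps_{il}$ is a symmetric sign. All these variables are independent of each other and of $X$. Let $\xi^1,\xi^2,\ldots$ be independent copies of $\xi$.

\begin{theorem}\label{thm:poisson}
Let $X$ be $\eta$-spectrally independent and $B$-stable, and let $f$ have order at most $d$. With a constant $C$ depending only on $d$, $\eta$ and $B$, we have for all $p\ge2$
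\begin{equation}\label{eq:poisson}
\|f(X)-\E f(X)\|_p\le C\sum_{k=1}^d\big\|\E_X\,\partial_{\xi^1}\cdots\partial_{\xi^k}f(X)\big\|_p .
\end{equation}
\end{theorem}

The $k$-th term on the right is the norm of a decoupled canonical $U$-statistic in independent variables. For $f=\sum_ig_i(x_i)$ we have $\|\partial_\xi f\|_2^2=\sum_i\Var g_i(X_i)$. Hence the case $d=1$, $p=2$ of \eqref{eq:poisson}, applied to all the measures $\mu^\tau$, gives back \eqref{eq:SI} with constant $C^2$. So among stable measures, \emph{the comparison holds under all pinnings for all orders and all moments if and only if it holds for the variance of additive functionals.}

\subsection{Outline}

Section~\ref{sec:applications} contains applications. The three theorems are proved in Section~\ref{sec:proofs}, and the results of Section~\ref{sec:applications} in Section~\ref{sec:proofs2}. In Section~\ref{sec:discussion} we relate spectral independence to functional inequalities and describe the limits of our results.

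\section{Applications}\label{sec:applications}

\subsection{Uniform bounds}

Since \eqref{eq:gauss} holds in every normed space, it covers suprema of polynomials over an arbitrary family. We spell out the case $d=2$. Let $(t_{ij})$ be a symmetric matrix with entries in $\mathcal B$ and zero diagonal. With independent standard Gaussian variables $g_i,g_j'$ put
\[
T_0=\E\Big\|\sum_{i,j}t_{ij}g_ig_j'\Big\|,\qquad
T_1=\E\sup_{|u|\le1}\Big\|\sum_{i,j}t_{ij}u_ig_j'\Big\|,\qquad
T_2=\sup_{|u|,|v|\le1}\Big\|\sum_{i,j}t_{ij}u_iv_j\Big\|.
\]

\begin{corollary}\label{cor:banach}
Let $X\in[-1,1]^n$ be $\eta$-spectrally independent, and let $Q=\sum_{i,j}t_{ij}(X_i-\E X_i)(X_j-\E X_j)$. With an absolute constant $C$, we have for all $t\ge1$
\[
\PP\Big(\|Q-\E Q\|> C\eta^2\big(T_0+\sqrt t\,T_1+t\,T_2\big)\Big)\le e^{-t}.
\]
\end{corollary}

The uniform bounds of \cite[Section 2.1]{GSS} control deviations above the expected norm, but give no estimate of that expectation. Corollary~\ref{cor:banach} bounds it, and none of $T_0,T_1,T_2$ involves the law of $X$. The estimates of \cite{ALM20,BMM26,Zh26} for the Gaussian side can be inserted into \eqref{eq:gauss} in the same way.

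\subsection{Polynomials in random bases and random matchings}

Let $P_k$ be the set of partitions of $[k]$. For a $k$-tensor $A$ and $\mathcal J\in P_k$, recall the norm from \cite{La06},
\[
\|A\|_{\mathcal J}=\sup\Big\{\sum_{i_1,\ldots,i_k}A_{i_1\ldots i_k}\prod_{J\in\mathcal J}x^{J}_{i_J}\ :\ |x^J|\le1\text{ for all }J\in\mathcal J\Big\},\qquad i_J=(i_s)_{s\in J}.
\]

\begin{corollary}\label{cor:poly}
In the setting of Theorem~\ref{thm:main}, let $f$ be real-valued and of degree at most $d$. With a constant $C$ depending only on $d$, we have for all $t>0$
\begin{equation}\label{eq:poly}
\PP\big(|f(X)-\E f(X)|\ge t\big)\le2\exp\Big(-\frac1C\min_{k\le d}\ \min_{\mathcal J\in P_k}\Big(\frac{t}{\eta^k\|\E\nabla^{(k)}f(X)\|_{\mathcal J}}\Big)^{2/|\mathcal J|}\Big).
\end{equation}
\end{corollary}

This is the inequality proved in \cite{AKPS19,GSS,APS22} under (modified) logarithmic Sobolev inequalities. A finer bound follows from \eqref{eq:rad} and the moment formula for Rademacher chaos in \cite{Me26}. Here are two classes of examples.

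\begin{corollary}\label{cor:comb}
Let $X\in\{0,1\}^n$ be the indicator vector of a uniformly random basis of a matroid, or of a uniformly random matching of a graph. Then Theorem~\ref{thm:main} and Corollaries~\ref{cor:banach} and~\ref{cor:poly} hold with $\eta$ an absolute constant.
\end{corollary}

For a matroid with at least two bases, \eqref{eq:LSI} fails for every $\sigma^2$, since each coordinate is determined by the others. For matchings of a star with $\Delta$ edges, the indicator of one edge shows that $\sigma^2\ge\log(\Delta+1)$.

\subsection{Bernstein inequalities for $U$-statistics}

Let $\Omega=\{(i,a):i\in[n],\,a\in\X_i\}$, with the measure $m(i,a)=\mu_i(a)$. Let $D_{(i,a)}f(x)$ be the value of $f$ with $x_i$ replaced by $a$, minus its value with $x_i$ integrated against $\mu_i$. Define kernels on $\Omega^k$ by
\[
h_k(u_1,\ldots,u_k)=\E\,D_{u_1}\cdots D_{u_k}f(X).
\]
They vanish if two of the sites coincide. For independent $X_i$ they are the Hoeffding projections of $f$. For $I\subset[k]$ and a partition $\mathcal J$ of $I$, let
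\[
\|h_k\|_{I,\mathcal J}=\max_{u_{[k]\setminus I}}\ \sup\Big\{\Big|\int h_k(u)\prod_{J\in\mathcal J}\varphi_J(u_J)\,dm^{\otimes I}(u_I)\Big|\ :\ \|\varphi_J\|_{L^2(m^{\otimes J})}\le1\Big\}.
\]
For $I=\emptyset$ this is $\max|h_k|$, and $|\mathcal J|=0$.

\begin{corollary}\label{cor:U}
In the setting of Theorem~\ref{thm:poisson}, we have for all $t>0$, with $C=C(d,\eta,B)$,
\[
\PP\big(|f(X)-\E f(X)|\ge t\big)\le2\exp\Big(-\frac1C\min_{k\le d}\ \min_{I,\mathcal J}\Big(\frac t{\|h_k\|_{I,\mathcal J}}\Big)^{2/(|\mathcal J|+2k-2|I|)}\Big).
\]
\end{corollary}

For independent variables this is Adamczak's inequality \cite{Ad06}. For $d=2$ it has the four regimes $t^2$, $t$, $t^{2/3}$ and $t^{1/2}$ of \cite{GLZ00}. Unlike the bound in \cite[Section 2.3]{GSS}, it has a variance in its sub-Gaussian term, and its constant does not deteriorate when some symbols are rare. It applies to two of the models discussed in \cite{GSS}, now uniformly in the degree.

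\begin{corollary}\label{cor:models}
Let $\delta\in(0,1)$ and consider a graph of maximum degree at most $\Delta$, where $\Delta\ge3$. Theorem~\ref{thm:poisson} and Corollary~\ref{cor:U} hold with $C=C(d,\delta)$ for
\begin{enumerate}
\item[(a)] the hard-core model with fugacity $\lambda\le(1-\delta)(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$;
\item[(b)] uniform proper $q$-colorings, if the graph is triangle-free and $q\ge(\alpha^*+\delta)\Delta$, where $\alpha^*\approx1.763$ solves $\alpha=e^{1/\alpha}$.
\end{enumerate}
\end{corollary}

\section{Comparison inequalities under spectral independence: Proofs}\label{sec:proofs}

\subsection{Small external fields}

We need the dual form of \eqref{eq:SI}. If a measure is $\lambda$-spectrally independent, then under it every function $F$ satisfies
\begin{equation}\label{eq:dual}
\sum_j\Var\big(\E[F\mid X_j]\big)\le\lambda\Var F .
\end{equation}
Indeed, the left hand side equals $\Cov(F,\sum_j\E[F\mid X_j])$, so that \eqref{eq:dual} follows from the Cauchy--Schwarz inequality and \eqref{eq:SI}.

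The next lemma is the basis of all three theorems. Its proof is a trickle-down argument in the spirit of \cite{AKV24}. The link between external fields and pinnings goes back to \cite{CE22,CFYZ22}.

\begin{lemma}\label{lem:field}
Let $\mu$ be $\eta$-spectrally independent, and let $g_i:\X_i\to\R$ satisfy $\osc g_i\le1/(10\eta)$ for all $i$. Then the probability measure proportional to $\exp(\sum_ig_i(x_i))\,\mu(x)$ is $4\eta$-spectrally independent.
\end{lemma}

\begin{proof}
We may assume $0\le g_i\le\kappa:=1/(10\eta)$. For $s\in[0,1]$ and a pinning $\tau$, let $\E^\tau_s$ and $\Var^\tau_s$ refer to the measure proportional to $\exp(s\sum_ig_i)\mu^\tau$. Its support does not depend on $s$. Put $\lambda(s)=2\eta(1+s)$. For a tuple $(f_i)$ of functions $f_i=f_i(X_i)$ with sum $F$, define
\[
V_s^\tau=\sum_i\Var_s^\tau f_i,\qquad Q_s^\tau=\Var_s^\tau F-\lambda(s)V_s^\tau .
\]
It suffices to show that $Q_1^\tau\le0$ for all $\tau$ and $(f_i)$.

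By homogeneity we may restrict ourselves to the compact set $\mathcal K$ of pairs $(\tau,(f_i))$ such that $V_0^\tau=1$ and each $f_i$ is $\mu^\tau$-centered and vanishes off the support of $X_i$ under $\mu^\tau$. On $\mathcal K$ we have $Q^\tau_0\le-\eta$, and $V_s^\tau>0$ for all $s$. Suppose that $\max_{\mathcal K}Q^\tau_s$ has a zero in $[0,1]$. Let $s$ be the first zero, and fix a maximizing pair. For this pair $Q_s^\tau=0$ and $\partial_sQ_s^\tau\ge0$. Moreover, the tilted measure at time $s$ is $\lambda(s)$-spectrally independent.

Write $\E$ and $\Var$ for $\E_s^\tau$ and $\Var_s^\tau$. For any function $U$ we have $\partial_s\Var U=\sum_j\Cov((U-\E U)^2,g_j)$. Conditioning on $X_j$, this becomes
\[
\partial_s\Var U=\sum_j\Big(\E\big[g_j\Var(U\mid X_j)\big]+\E\big[g_j\,(\E[U\mid X_j]-\E U)^2\big]-\E[g_j]\Var U\Big).
\]
We apply this to $U=F$ and to each $U=f_i$. For the $f_i$ we discard the middle terms, which are non-negative and enter $Q_s^\tau$ with a negative sign. If $(\tau,X_j)$ denotes the pinning which also fixes $X_j$, we get
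\[
\partial_sQ_s^\tau\le\sum_j\E\big[g_jQ_s^{(\tau,X_j)}\big]+\kappa\sum_j\Var\big(\E[F\mid X_j]\big)-Q_s^\tau\sum_j\E g_j-2\eta V_s^\tau .
\]
The first sum is non-positive and the third term vanishes. By \eqref{eq:dual}, the second term is at most $\kappa\lambda(s)\Var F=\kappa\lambda(s)^2V_s^\tau\le1.6\,\eta V_s^\tau$. Thus $\partial_sQ_s^\tau<0$, a contradiction.
\end{proof}

\subsection{Gaussian and Rademacher chaos}

\begin{proof}[Proof of Theorem~\ref{thm:dilation}]
Let $\gamma$ be the standard Gaussian measure on $\R^q$ conditioned on $[-1,1]^q$. It is centered and has covariance $\varsigma^2\,\mathrm{Id}$ with $\varsigma^2=0.29\ldots>1/4$. Put $\theta=1/(21\eta)$. Given $X$, let $Y_1,\ldots,Y_n$ be independent, where $Y_i$ has density $1+\theta\langle X_i,y_i\rangle$ with respect to $\gamma$. This is a probability density because $|\langle X_i,y_i\rangle|\le1$ by \eqref{eq:ball}. We have $\E[Y_i\mid X]=\theta\varsigma^2X_i$, so $Z=Y/(\theta\varsigma^2)$ satisfies (i).

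On $[-1,1]^{qn}$, the Lebesgue density of $Y$ is proportional to $e^{-|y|^2/2}P(y)$, where
\[
P(y)=\E\prod_{i=1}^n\big(1+\theta\langle X_i,y_i\rangle\big).
\]
Fix $y$. Let $\E_y$ and $\Var_y$ refer to $\mu$ tilted by the fields $g_i(x_i)=\log(1+\theta\langle x_i,y_i\rangle)$. Since $\theta/(1-\theta)\le1/(20\eta)$, we have $\osc g_i\le1/(10\eta)$, and Lemma~\ref{lem:field} applies. For $v\in(\R^q)^n$ put
\[
\varphi_i=\frac{\theta\langle X_i,v_i\rangle}{1+\theta\langle X_i,y_i\rangle},\qquad\text{so that}\quad|\varphi_i|\le\frac{|v_i|}{20\eta}.
\]
Differentiating twice, we find
\[
\partial_v^2\log P(y)=\Var_y\Big(\sum_i\varphi_i\Big)-\sum_i\E_y\varphi_i^2\le4\eta\sum_i\E_y\varphi_i^2\le\frac{|v|^2}{100}.
\]
Hence the potential of $Y$ has Hessian at least $0.99\,\mathrm{Id}$. As $1/(\theta\varsigma^2)\le84\eta$ and $84/\sqrt{0.99}<85$, property (ii) follows.
\end{proof}

The next lemma gives the two first order inequalities which we shall iterate. Part (a) is a standard combination of known results. Part (b) makes use of the boundedness of $Z$, through the displacement convexity of McCann \cite{Mc97}; compare also \cite{CMS06}.

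\begin{lemma}\label{lem:onestep}
Let $Z$ satisfy (ii) of Theorem~\ref{thm:dilation}. Let $f$ be a polynomial with values in a normed space $\mathcal B$, and let $G^1$ and $\eps^1$ be independent of $Z$.
\begin{enumerate}
\item[(a)] For $p\ge1$ we have $\|f(Z)-\E f(Z)\|_p\le\frac\pi2L\,\|\partial_{G^1}f(Z)\|_p$.
\item[(b)] If $\mathcal B=\R$ and $p\ge2$, then $\|f(Z)-\E f(Z)\|_p\le CL\,\|\partial_{\eps^1}f(Z)\|_p$, where $C$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Caffarelli's contraction theorem \cite{Ca00}, we may write $Z=\Phi(G)$ with a standard Gaussian vector $G$ and an $L$-Lipschitz map $\Phi$. The Maurey--Pisier inequality \cite[Theorem 2.2]{Pi86} states that $\|h(G)-\E h(G)\|_p\le\frac\pi2\|Dh(G)G^1\|_p$ for locally Lipschitz maps $h$ into a finite-dimensional normed space. Apply it to $h=f\circ\Phi$. Given $G$, the vector $D\Phi(G)G^1$ is centered Gaussian with covariance at most $L^2\,\mathrm{Id}$. By Jensen's inequality it may be replaced by $LG^1$.

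(b) For $a\in\R^{qn}$ let $|a|_{(p)}=\sup\{\langle a,v\rangle:|v|_\infty\le1,\ |v|\le\sqrt p\}$. By Hitczenko's inequality \cite{Hi93}, $|a|_{(p)}\le C\|\langle a,\eps^1\rangle\|_p$. Put $h=|\nabla f|_{(p)}$ and assume $\E f(Z)=0$. Since we may pass to $-f$, it is enough to prove
\begin{equation}\label{eq:fplus}
\|f_+(Z)\|_p\le\pi L\,\|h(Z)\|_p .
\end{equation}
We may assume that the left hand side is positive. Let $\nu$ be the law of $Z$, let $p'=p/(p-1)$, and put
\[
\rho=\frac{f_+^{p-1}}{\int f_+^{p-1}d\nu},\qquad N=\|\rho\|_{L^{p'}(\nu)}\ge1.
\]
Then $\int f\rho\,d\nu=N\|f_+(Z)\|_p$. Let $\Phi$ be the Brenier map from $\nu$ to $\rho\nu$, and set $v=\Phi(Z)-Z$ and $Z_s=Z+sv$ for $s\in[0,1]$. By \cite[Proposition 1.3 and Theorem 4.4]{Mc97}, $Z_s$ has a density $\rho_s$ with respect to $\nu$, and almost surely
\[
e^{-V(Z)}=\rho_s(Z_s)\,e^{-V(Z_s)}\det\big((1-s)\mathrm{Id}+sD\Phi(Z)\big),
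\]
where $D\Phi(Z)$ is symmetric and positive definite. The determinant is at least $(\det D\Phi(Z))^s$. We combine this with the same identity for $s=1$ and with the uniform convexity of $V$, and obtain
\begin{equation}\label{eq:displacement}
\rho_s(Z_s)\le\rho(Z_1)^s\exp\Big(-\frac{s(1-s)|v|^2}{2L^2}\Big).
\end{equation}
Since $|v|_\infty\le2L$, we have $\langle\nabla f(Z_s),v\rangle\le w\,h(Z_s)$ with $w=\max(2L,|v|/\sqrt p)$. By H\"older's inequality,
\[
\E\langle\nabla f(Z_s),v\rangle\le\big\|w\,\rho_s(Z_s)^{1/p}\big\|_{p'}\Big(\E\frac{h(Z_s)^p}{\rho_s(Z_s)}\Big)^{1/p}\le\big\|w\,\rho_s(Z_s)^{1/p}\big\|_{p'}\,\|h(Z)\|_p .
\]
From \eqref{eq:displacement} and $xe^{-ax^2}\le(2ea)^{-1/2}$ we get
\[
w\,\rho_s(Z_s)^{1/p}\le\frac{L}{\sqrt{s(1-s)}}\,\rho(Z_1)^{s/p}.
\]
As $1+p'/p=p'$, Jensen's inequality gives $\|\rho(Z_1)^{s/p}\|_{p'}\le(\int\rho^{p'}d\nu)^{s/p'}=N^s\le N$. Therefore
\[
N\|f_+(Z)\|_p=\E f(Z_1)-\E f(Z_0)=\int_0^1\E\langle\nabla f(Z_s),v\rangle\,ds\le\pi LN\|h(Z)\|_p,
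\]
which is \eqref{eq:fplus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Z$ from Theorem~\ref{thm:dilation}. By (i), every multi-affine $g$ satisfies $\E[g(Z)\mid X]=g(X)$. All derivatives of $f$ are multi-affine, so
\[
\|f(X)-\E f(X)\|_p\le\|f(Z)-\E f(Z)\|_p,\qquad\E\nabla^{(k)}f(Z)=\E\nabla^{(k)}f(X).
\]
We now iterate as in \cite{AW15}. Let $K=\pi L/2$, let $A_k=\|\partial_{G^1}\cdots\partial_{G^k}f(Z)\|_p$, and let $M_k$ be the $k$-th norm on the right hand side of \eqref{eq:gauss}. Lemma~\ref{lem:onestep}(a) gives $\|f(Z)-\E f(Z)\|_p\le KA_1$. Applied conditionally on $G^1,\ldots,G^k$, it also gives $A_k\le M_k+KA_{k+1}$. Hence
\[
\|f(X)-\E f(X)\|_p\le\sum_{k=1}^{d-1}K^kM_k+K^dA_d .
\]
If $f$ has degree at most $d$, then $A_d=M_d$. In general, $A_d\le\sup_{|z|_\infty\le L}\|\partial_{G^1}\cdots\partial_{G^d}f(z)\|_p$. The proof of \eqref{eq:rad} is the same, with part (b) of the lemma in place of part (a).
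\end{proof}

\subsection{Poisson chaos}

Throughout this subsection, $\mu$ is $\eta$-spectrally independent and $B$-stable. Let $\omega_1,\ldots,\omega_n$ be independent symmetric signs, independent of $X$, and let $S=\{i:\omega_i=1\}$. In place of $Z$ we use
\begin{equation}\label{eq:Xhat}
\widehat X_i=\delta_{X_i}+\omega_i(\delta_{X_i}-\mu_i).
\end{equation}
Note that $\widehat X_i=\mu_i$ for $i\notin S$. Thus $\widehat X$ is a function of $Y=(S,X_S)$, and $\E[f(\widehat X)\mid X]=f(X)$. We set
\[
W_f=f(\widehat X)-f(X).
\]
We shall first bound $f(X)-\E f(X)$ in terms of $W_f$, and then bound $W_f$ in terms of Poisson noise.

The first step uses that the passage from $X$ to $Y$ contracts relative entropy. Results of this kind are known for marginals bounded below \cite{CLV21} and for binary variables \cite{CE22,CFYZ22}; see also \cite{JPV26}. We give a proof which is uniform in the state spaces. For a law $\nu$ of $X$, let $\nu_T$ be the law of $X_T$ and $\nu_Y$ the law of $Y$.

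\begin{lemma}\label{lem:contraction}
There is $\gamma=\gamma(\eta,B)\in(0,1)$ such that $H(\nu_Y|\mu_Y)\le(1-\gamma)H(\nu|\mu)$ for all $\nu\ll\mu$.
\end{lemma}

\begin{proof}
Let $|g_i|\le\kappa:=1/(20\eta)$ and $F=\sum_ig_i(X_i)$. For $s\in[0,1]$, let $\E_s$ refer to $\mu$ tilted by $e^{sF}$, and put $V(s)=\E_s\sum_ig_i^2$. By Lemma~\ref{lem:field}, $\Var_sF\le4\eta V(s)$ and $\Var_s(\sum_ig_i^2)\le4\eta\kappa^2V(s)$. It follows that $V'(s)=\Cov_s(F,\sum_ig_i^2)\le V(s)/5$, and hence
\[
\log\E e^{F-\E F}=\int_0^1(1-s)\Var_sF\,ds\le3\eta V(0).
\]
Choose $g_i=\kappa(\nu_i-\mu_i)/(\nu_i+\mu_i)$, and put $\Theta=\sum_{i,a}(\nu_i(a)-\mu_i(a))^2/(\nu_i(a)+\mu_i(a))$. Then $\E_\nu F-\E F=\kappa\Theta$ and $V(0)\le\kappa^2\Theta$. The variational formula for the entropy gives $\kappa\Theta\le H(\nu|\mu)+3\eta\kappa^2\Theta$, so that $\Theta\le24\eta H(\nu|\mu)$.

Next, let $\widetilde\mu_i$ be the average, under $\nu$, of the conditional $\mu$-law of $X_i$ given $X_{[i-1]}$. By stability, $\widetilde\mu_i\le B\mu_i$. By the chain rule and convexity, $\sum_iH(\nu_i|\widetilde\mu_i)\le H(\nu|\mu)$. Write $\psi(x,y)=x\log(x/y)-x+y\ge0$. If $x\le(eB)^2y$, then
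\[
\psi(x,y)\le\frac{(x-y)^2}y\le9B^2\,\frac{(x-y)^2}{x+y}.
\]
If $x>(eB)^2y$ and $\widetilde y\le By$, then $\psi(x,\widetilde y)\ge x(\log(x/y)-\log(eB))\ge\psi(x,y)/2$. Summing over $i$ and $a$, with $x=\nu_i(a)$, $y=\mu_i(a)$ and $\widetilde y=\widetilde\mu_i(a)$, we arrive at
\begin{equation}\label{eq:EI}
\sum_iH(\nu_i|\mu_i)\le\Lambda\,H(\nu|\mu),\qquad\Lambda=2+216B^2\eta .
\end{equation}
The same holds for each $\mu^\tau$, on the sites which are not pinned.

Finally, let $T$ contain each site independently with probability $1-\theta$, and put $\phi(\theta)=H(\nu|\mu)-\E H(\nu_T|\mu_T)$. By the chain rule, $\phi(\theta)$ is the mean of $H(\nu^\tau|\mu^\tau)$, where $\tau$ pins the sites in $T$ according to $\nu$. Differentiating the weights of $T$ and using the chain rule once more,
\[
\theta\phi'(\theta)=\E\sum_{i\notin T}\big(H(\nu_{T\cup\{i\}}|\mu_{T\cup\{i\}})-H(\nu_T|\mu_T)\big)=\E\sum_{i\notin T}H(\nu_i^\tau|\mu_i^\tau)\le\Lambda\phi(\theta).
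\]
Thus $\phi(1/2)\ge2^{-\Lambda}\phi(1)$, which is the claim with $\gamma=2^{-\Lambda}$.
\end{proof}

\begin{lemma}\label{lem:quantile}
For every $f$ and $p\ge2$, we have with $C=C(\eta,B)$
\[
\|f(X)-\E f(X)\|_p\le CM,\qquad\text{where}\quad M=\sup_{2\le r\le p}\sqrt{p/r}\,\|W_f\|_r .
\]
\end{lemma}

\begin{proof}
Write $F=f(X)$, $\widehat F=f(\widehat X)$ and $W=\widehat F-F$, and assume $\E F=0$. Applying Lemma~\ref{lem:contraction} to $\nu=(1+tf)\mu$ and letting $t\to0$, we get $\|\E[F\mid Y]\|_2^2\le(1-\gamma)\|F\|_2^2$. Since $\|F\|_2^2=\E F\widehat F=\E(\E[F\mid Y]\widehat F)$, it follows that
\[
\|F\|_2^2\le(1-\gamma)\|\widehat F\|_2^2=(1-\gamma)\big(\|F\|_2^2+\|W\|_2^2\big).
\]
Hence $\|F\|_2\le\gamma^{-1/2}M$.

For $u>0$ define the non-decreasing functions
\[
a(u)=\max\{t:\PP(|F|\ge t)\ge e^{-u}\},\qquad w(u)=\min\{t\ge0:\PP(|W|>t)\le e^{-u}\}.
\]
If $\mathcal E$ is a standard exponential variable, then $a(\mathcal E)$ and $w(\mathcal E)$ have the laws of $|F|$ and $|W|$. Put $\beta=1-\gamma/2$, $u_0=8/\gamma$ and $b=\log(4/\gamma)\le u_0$. We claim that
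\begin{equation}\label{eq:recursion}
a(u)\le a(\beta u)+2w(u+b)\qquad\text{for }u\ge u_0 .
\end{equation}
Let $t=w(u+b)$, $A=\{|F|\ge a(u)\}$ and $A'=\{|\widehat F|\ge a(u)-t\}$. The event $A$ depends on $X$ only, and $A'$ on $Y$ only. We have $\PP(A)\ge e^{-u}$ and $\PP(|W|>t)\le e^{-u}\gamma/4$, so that $\PP(A'\mid A)\ge1-\gamma/4$. Lemma~\ref{lem:contraction} for $\nu=\mu(\cdot\mid A)$ and the data processing inequality give
\[
(1-\gamma)u\ge H(\nu_Y|\mu_Y)\ge(1-\gamma/4)\log\frac1{\PP(A')}-\log2 .
\]
Thus $\PP(A')\ge\exp(-(1-3\gamma/4)u-1)\ge e^{1-\beta u}$, and
\[
\PP\big(|F|\ge a(u)-2t\big)\ge\PP(A')-\PP(|W|>t)\ge e^{-\beta u}.
\]
This proves \eqref{eq:recursion}. By iteration,
\[
a(u)\le a(u_0)+2w(u+b)+2\sum_{j\ge1:\ \beta^ju\ge u_0}w(\beta^ju+b).
\]
Markov's inequality gives $a(u_0)\le e^{u_0/2}\|F\|_2\le CM$. With the exponent $r=\min(s,p)$, it also gives $w(s)\le eM\sqrt{s/p}\,e^{s/p}$ for $s\ge2$. In the last sum we have $\beta^ju+b\le2\beta^ju$, so this sum is at most $CM\sqrt{u/p}\,e^{\beta u/p}$. Now put $u=\mathcal E$ and take $L^p$ norms. We have $\|w(\mathcal E+b)\|_p\le e^{b/p}\|W\|_p\le CM$ and
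\[
\int_0^\infty(u/p)^{p/2}e^{-(1-\beta)u}\,du\le(1-\beta)^{-p}.
\]
This completes the proof.
\end{proof}

We turn to the second step. The first half of the next proof is a decoupling argument of a classical kind, compare \cite{Kw87}.

\begin{lemma}\label{lem:decouple}
If $f$ has order at most $d$, then for $r\ge1$ we have, with $C=C(d,B)$,
\[
\|W_f\|_r\le C\sum_{k=1}^d\|\partial_{\xi^1}\cdots\partial_{\xi^k}f(X)\|_r .
\]
\end{lemma}

\begin{proof}
Fix $X$ for the moment. By \eqref{eq:Xhat}, $\psi(\omega)=f(\widehat X)$ is a multilinear polynomial in $\omega$ of degree at most $d$. If $\psi_k$ are its homogeneous parts, then $W_f=\sum_{k\ge1}\psi_k(\omega)$. With further independent symmetric signs $\eps_i$, put
\[
R=\sum_{i\notin S}\eps_i\,\partial_i\psi(\omega)=\sum_i\frac{1-\omega_i}2\,\eps_i\,\partial_i\psi(\omega).
\]
Let $|t|\le1/3$. We introduce signs $\sigma_i$ such that the triples $(\omega_i,\eps_i,\sigma_i)$ are independent and have density $1+t\sigma_i(\omega_i+(1-\omega_i)\eps_i)$ with respect to the uniform measure. Both $(\omega_i,\eps_i)$ and $\sigma_i$ are then uniformly distributed, and
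\[
\E[\omega_i\mid\sigma_i]=\E\Big[\frac{1-\omega_i}2\,\eps_i\Bigm|\sigma_i\Big]=t\sigma_i .
\]
Since $\partial_i\psi$ is multilinear and does not involve $\omega_i$, we get $\E[R\mid\sigma]=\sum_kkt^k\psi_k(\sigma)$. Hence the $L^r$-valued polynomial $t\mapsto\sum_kkt^k\psi_k(\omega)$ is bounded by $\|R\|_r$ on $[-1/3,1/3]$. By Lagrange interpolation, its coefficients are bounded by $C(d)\|R\|_r$. Integrating over $X$, we obtain
\begin{equation}\label{eq:WR}
\|W_f\|_r\le C(d)\,\|R\|_r .
\end{equation}

Now condition on $Y=(S,X_S)$ instead. This fixes $\widehat X$, and hence the functions $v_i(a)=D_{(i,a)}f(\widehat X)$, the derivatives of $f$ at $\widehat X$ in the directions $\delta_a-\mu_i$. In the notation of \eqref{eq:xi},
\[
R=\sum_{i\notin S}\eps_iv_i(X_i),\qquad\partial_\xi f(\widehat X)=\sum_i\sum_{l\le N_i}\eps_{il}v_i(Y_{il}).
\]
We compare the conditional laws of these sums by a coupling. Go through the sites $i\notin S$ in increasing order. Let $m_i$ be the conditional law of $X_i$ given $X_S$ and the values generated so far. By stability, $m_i\le B\mu_i$. Put $\kappa=1/(2B)$. If $N_i\ge1$, then with probability
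\[
\frac{\kappa\,m_i(Y_{i1})}{(1-e^{-1})\,\mu_i(Y_{i1})}\le1
\]
set $\beta_i=1$ and $X_i=Y_{i1}$. In all other cases set $\beta_i=0$ and draw $X_i$ from $m_i$. Given the past, $X_i$ and $\beta_i$ are independent, $X_i$ has law $m_i$, and $\beta_i$ is Bernoulli with mean $\kappa$. So $X$ has the correct conditional law and is independent of $(\beta_i)$.

Take $\eps_i=\eps_{i1}$. Averaging over $(\beta_i)$ turns $\sum_{i\notin S}\beta_i\eps_{i1}v_i(X_i)$ into $\kappa R$. On the other hand, this sum consists of some of the terms of $\partial_\xi f(\widehat X)$, selected independently of the signs. Two applications of Jensen's inequality show that
\[
\kappa^r\,\E\big[|R|^r\bigm|Y\big]\le\E\big[|\partial_\xi f(\widehat X)|^r\bigm|Y\big].
\]
The right hand side depends only on $Y$ and on the law of $\xi$. Thus we may again take $\xi$ to be independent of $(X,\omega)$. Together with \eqref{eq:WR}, this gives
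\[
\|W_f\|_r\le C\,\|\partial_\xi f(\widehat X)\|_r\le C\big(\|\partial_\xi f(X)\|_r+\|W_{\partial_\xi f}\|_r\big).
\]
For fixed $\xi$, the function $\partial_\xi f$ has order at most $d-1$, and $W_g=0$ for constant $g$. The lemma follows by induction on $d$.
\end{proof}

The reason for using Poisson noise is that its moments grow at least as fast as Gaussian ones.

\begin{lemma}\label{lem:growth}
If $U$ is a symmetric compound Poisson variable with bounded jumps, then $\|U\|_r\le3\sqrt{r/p}\,\|U\|_p$ for $2\le r\le p$.
\end{lemma}

\begin{proof}
We have $\E e^{tU}=\exp(\sum_{j\ge1}b_jt^{2j})$ with $b_j\ge0$. By the exponential formula,
\[
a_k:=\frac{k!}{(2k)!}\,\E U^{2k}=\sum_{\mathcal J\in P_k}\prod_{J\in\mathcal J}|J|!\,b_{|J|}.
\]
A partition of $[k]$ and a partition of $[l]$ combine to a partition of $[k+l]$, so $a_{k+l}\ge a_ka_l$. As $k^k\le(2k)!/k!\le(2k)^k$, it follows that $\|U\|_{2k}\le\sqrt{2/l}\,\|U\|_{2kl}$ for all $k,l\in\mathbb N$. If $p\le4r$, the claim is trivial. Otherwise choose $2k\in[r,2r]$ and $l=\lfloor p/(2k)\rfloor\ge p/(4r)$.
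\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Put $U_k=\partial_{\xi^1}\cdots\partial_{\xi^k}f(X)$. Given $X,\xi^2,\ldots,\xi^k$, this is a symmetric compound Poisson variable. By Lemma~\ref{lem:growth} and Jensen's inequality, $\|U_k\|_r\le3\sqrt{r/p}\,\|U_k\|_p$ for $2\le r\le p$. Lemmas~\ref{lem:quantile} and~\ref{lem:decouple} now give
\[
\|f(X)-\E f(X)\|_p\le C\sum_{k=1}^d\|U_k\|_p\le C\sum_{k=1}^d\big(\|\E_XU_k\|_p+\|U_k-\E_XU_k\|_p\big).
\]
Given $\xi^1,\ldots,\xi^k$, the variable $U_k$ is a function of $X$ of order at most $d-k$. By induction on the order, $\|U_k-\E_XU_k\|_p\le C\sum_{l=k+1}^d\|\E_XU_l\|_p$. This proves \eqref{eq:poisson}.
\end{proof}

\section{Chaos, polynomials and $U$-statistics: Proofs}\label{sec:proofs2}

We pass from moments to tails by the usual inequality $\PP(\|U\|>e\|U\|_p)\le e^{-p}$, choosing $p$ according to the level $t$.

\begin{proof}[Proof of Corollary~\ref{cor:banach}]
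The polynomial $Q$ has mean gradient zero and Hessian $2(t_{ij})$. By \eqref{eq:gauss},
\[
\|Q-\E Q\|_p\le2(c\eta)^2\Big\|\sum_{i,j}t_{ij}g_ig_j'\Big\|_p .
\]
Gaussian concentration, applied first in $(g_i)$ and then in $(g_j')$, bounds the last norm by $C(T_0+\sqrt p\,T_1+pT_2)$. Take $p=t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Insert into \eqref{eq:gauss} the bound
\[
\|\langle A,G^1\otimes\cdots\otimes G^k\rangle\|_p\le C(k)\sum_{\mathcal J\in P_k}p^{|\mathcal J|/2}\|A\|_{\mathcal J},\qquad p\ge2,
\]
which is due to Lata{\l}a \cite{La06}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comb}]
The basis generating polynomial of a matroid is log-concave on the positive orthant \cite{AOV21}. At the point $(1,\ldots,1)$ this means that $\Var\langle v,X\rangle\le\sum_ip_iv_i^2$, where $p_i=\E X_i$. For the dual matroid it gives $\Var\langle v,X\rangle\le\sum_i(1-p_i)v_i^2$. Split $v_i=(1-p_i)v_i+p_iv_i$, and apply the first bound to the first part and the second bound to the second part. This yields $\Var\langle v,X\rangle\le2\sum_ip_i(1-p_i)v_i^2$. Pinnings correspond to minors, so $\eta=2$.

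The uniform matching of any graph is spectrally independent with an absolute constant, by the degree-free bound of Chen, Chen and Zhang \cite{CCZ26}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:U}]
Adamczak \cite[Theorem 6]{Ad06} proved that a decoupled $U$-statistic of order $k$ in independent variables, with bounded canonical kernels $h$, has $L^p$ norm at most
\begin{equation}\label{eq:adamczak}
C(k)\sum_{I,\mathcal J}p^{\,k-|I|+|\mathcal J|/2}\,\|h\|_{I,\mathcal J},\qquad p\ge2 .
\end{equation}
Here the norms are defined as in Section~\ref{sec:applications}, for the measure on pairs (index, value) given by the laws of the variables.

The direction $\xi$ is the limit in law, as $N\to\infty$, of the direction with components $\sum_{l\le N}\chi_{il}(\delta_{Y_{il}}-\mu_i)$, where the independent variables $\chi_{il}$ equal $\pm1$ with probability $1/(2N)$ each, and $0$ otherwise. With these directions, $\E_X\partial_{\xi^1}\cdots\partial_{\xi^k}f(X)$ becomes a decoupled canonical $U$-statistic in the pairs $(\chi^s_{il},Y^s_{il})$, with kernels $\chi^1\cdots\chi^k\,h_k$. Its norms are at most $\|h_k\|_{I,\mathcal J}$. For the coordinates outside $I$ this holds because $|\chi_{il}|\le1$. For those in $I$ it follows from the Cauchy--Schwarz inequality and $\sum_{l\le N}\E\chi_{il}^2=1$. By Fatou's lemma, the $k$-th term in \eqref{eq:poisson} is bounded by \eqref{eq:adamczak} with $h=h_k$.
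\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
Spectral independence with $\eta=\eta(\delta)$ is proved in \cite{CLV20} for (a) and in \cite{CGSV21,FGYZ21} for (b); see also Proposition~\ref{prop:criteria}(b). It remains to check stability. In \eqref{eq:stable} we may assume that the left hand side is positive, so that $a$ is not excluded by a neighbor pinned in $\tau$.

In case (a), each vertex is occupied with conditional probability at most $\lambda/(1+\lambda)$. Hence all neighbors of $i$ are vacant with $\mu^\tau$-probability at least $(1+\lambda)^{-\Delta}$, unless one of them is pinned to be occupied. So \eqref{eq:stable} holds with $B=(1+\lambda)^\Delta\le e^{12}$.

In case (b), each color has conditional probability at most $1/(q-\Delta)$ at each vertex. Hence $\mu^\tau(X_i=a)\ge q^{-1}(1-1/(q-\Delta))^\Delta$, and $B$ is bounded by an absolute constant.
\end{proof}

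\section{Spectral independence and functional inequalities}\label{sec:discussion}

We close by comparing \eqref{eq:SI} with the conditions used in earlier work. Both criteria below are known, see \cite{AJKPV24} for (a) and \cite{FGYZ21} for (b).

\begin{proposition}\label{prop:criteria}
\begin{enumerate}
\item[(a)] If each $\mu^\tau$ satisfies the Poincar\'e inequality
\[
\Var f\le\sigma^2\sum_i\E\Var\big(f\mid(X_j)_{j\ne i}\big),
\]
then \eqref{eq:SI} holds with $\eta=\sigma^2$. This is the case if each $\mu^\tau$ satisfies \eqref{eq:LSI}, or approximate tensorization of entropy with constant $\sigma^2$.
\item[(b)] For $i\ne j$, let $\Psi^\tau_{ij}$ be the largest total variation distance between the laws of $X_j$ under $\mu^\tau$ given two values of $X_i$, and let $\Psi_{ii}^\tau=0$. If all the matrices $\Psi^\tau$ have spectral radius at most $r$, then \eqref{eq:SI} holds with $\eta=1+r$.
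\end{enumerate}
\end{proposition}

\begin{proof}
For (a), take $f=\sum_ig_i(X_i)$ and use that $\E\Var(g_i\mid(X_j)_{j\ne i})\le\Var g_i$. The two entropy inequalities imply the Poincar\'e inequality by linearization.

For (b), the best constant in \eqref{eq:SI} for a given $\tau$ is the largest eigenvalue $\lambda$ of the map $(g_i)_i\mapsto(\E_{\mu^\tau}[\sum_jg_j\mid X_i])_i$ on centered tuples. An eigenvector satisfies $(\lambda-1)\osc g_i\le\sum_j\Psi^\tau_{ij}\osc g_j$, with oscillations taken over the supports. By the Perron--Frobenius theorem, $\lambda-1\le r$.
\end{proof}

Our assumption concerns all pinnings, whereas \eqref{eq:LSI} is required in \cite{GSS} for $\mu$ only. The Dobrushin-type conditions by which \eqref{eq:LSI} is verified there are inherited by pinnings, so all those models are covered. The same is true of the Sherrington--Kirkpatrick model at $\beta<1/2$, since with high probability it satisfies a Poincar\'e inequality uniformly over external fields \cite{Wa26}, and pinnings are limits of fields.

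The pinnings cannot be omitted from \eqref{eq:SI}. Let $u_1,u_2,v_1,\ldots,v_N$ be independent symmetric signs, and put $X_{ab}=u_av_b$. These variables are uncorrelated. But $\sum_bX_{1b}X_{2b}=Nu_1u_2$ has standard deviation $N$, while \eqref{eq:gauss} would give the order $\sqrt N$.

Our comparisons are upper bounds only. No reverse inequality holds in general, because $\sum_iX_i$ is constant for a random basis of a matroid. Moreover, in contrast to \eqref{eq:LSI}, they do not show that a general Lipschitz function, or the norm $\|f(X)\|$, concentrates around its own mean.

Two questions remain open. For linear functions the natural factor in \eqref{eq:gauss} is $\sqrt\eta$, and we do not know whether $(c\eta)^k$ can be replaced by $(c\eta)^{k/2}$ in all orders. We also do not know whether \eqref{eq:rad} and \eqref{eq:poisson} extend to arbitrary normed spaces.

\end{document}
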